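\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1in]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\RN{\mathbb{R}^N}
\def\calG{\mathcal{G}}
\def\calK{\mathcal{K}}
\def\calL{\mathcal{L}}
\def\calT{\mathcal{T}}
\def\e{\varepsilon}
\def\bw{\bar{w}}
\def\one{\mathbf{1}}
\def\Lul{L^r_{\rm ul}(\RN)}

\begin{document}

\title[Heat equations beyond the Sobolev exponent]{Semilinear heat equations beyond the Sobolev exponent: global solutions for arbitrary singular and nondecaying initial data}
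\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study $\partial_tu-\Delta u=|u|^{p-1}u$ on $\RN$ in supercritical Lebesgue spaces, where a nonnegative initial function may have no nonnegative solution. No upper bound on $p$ is imposed. Let $d\le N$ be the largest integer with $d<2(p+1)/(p-1)$, and let $1<r<d(p-1)/2$. We prove that every initial function in $L^r(\RN)$ has infinitely many global solutions which are continuous in $L^r(\RN)$ and classical for $t>0$. An analogous result holds in uniformly local spaces. In particular, the equation is locally solvable in $L^2(\RN)$ for every $N$ and every $p$. Global solvability fails for $r\ge p+1$, and our bound approaches $p+1$ as $p$ increases to the Sobolev exponent of any lower dimension. The solutions concentrate on infinitely many parallel planes of codimension $d$ as $t\to0$. The proof combines a frequency dependent Lyapunov--Perron formula, a fixed point argument over all scales and a convex Lyapunov function.
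\end{abstract}
\maketitle

\section{Introduction and main results}
This paper is concerned with the solvability of the Cauchy problem
\begin{equation}\label{P}
\begin{cases}
\partial_tu-\Delta u=f(u):=|u|^{p-1}u & \textrm{in}\ \RN\times(0,T),\\
u(x,0)=\phi(x) & \textrm{in}\ \RN,
\end{cases}
\end{equation}
where $N\ge1$, $p>1$, and $\phi$ need not be bounded or decay at infinity. We write $S(t):=e^{t\Delta}$ and
\[
r_c:=\frac{N(p-1)}{2},\qquad
p_S(n):=\begin{cases}(n+2)/(n-2) & \textrm{if}\ n\ge3,\\ \infty & \textrm{if}\ n=1,2.\end{cases}
\]
The norm of $L^r(\RN)$ is denoted by $\|\cdot\|_r$. The space $\Lul$ consists of the functions whose $L^r$ norms on unit balls are uniformly bounded.

The starting point of the theory is due to Weissler~\cite{W80}. See also \cite{BC96,QS07}.
\begin{proposition}\label{PW}
(i)(Existence) If $r\ge r_c$ and $r>1$, then (\ref{P}) has a local-in-time solution in $C([0,T);L^r(\RN))$ for every $\phi\in L^r(\RN)$.\\
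(ii)(Nonexistence) If $1\le r<r_c$, then some nonnegative $\phi\in L^r(\RN)$ admits no nonnegative local-in-time solution.
\end{proposition}
This dichotomy has been extended in many directions. Baras-Pierre~\cite{BP85} and Hisa-Ishige~\cite{HI18} studied measures as initial data. General nonlinearities were treated by Laister {\it et al.}~\cite{LRSV16} and Fujishima-Ioku~\cite{FI18}. Giraudon-Miyamoto~\cite{GM20} obtained the corresponding threshold for fractional equations in uniformly local spaces, and Fujishima {\it et al.}~\cite{FHIL24} identified the critical singularities.

All the nonexistence theorems in these papers concern \emph{nonnegative} solutions. They do not decide whether (\ref{P}) is solvable. This point is emphasized by Cazenave {\it et al.}~\cite[Section~1]{CDNW20}, and related problems were posed by Brezis-Cazenave~\cite{BC96}. The following results show that the maximum principle cannot be applied down to $t=0$.
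\begin{proposition}\label{PK}
Let $1+2/N<p<p_S(N)$ and $1\le r<r_c$.\\
(i)(\cite{HW82}) There is a positive self-similar solution which tends to $0$ in $L^r(\RN)$ as $t\to0$.\\
(ii)(\cite{CDNW19,CDNW20}) There are nonnegative $\phi\in L^r(\RN)$, with a singularity of order $|x|^{-2/(p-1)}$, which admit a sign-changing local solution but no nonnegative one.
\end{proposition}
Both assertions concern special data, and both rely on radial self-similar solutions that do not exist when $p\ge p_S(N)$. For $p$ below the Joseph--Lundgren exponent, Glogi\'c {\it et al.}~\cite{GHLL25} proved nonuniqueness for certain singular data. For nonuniqueness in $L^1$ when $p=1+2/N$, see Torebek~\cite{T26}. Our purpose is to solve (\ref{P}) for \emph{arbitrary} data in supercritical spaces when $p\ge p_S(N)$.

\begin{definition}\label{D}
A function $u\in L^\infty_{\rm loc}((0,T);L^\infty(\RN))$ is a solution of (\ref{P}) if
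\begin{equation}\label{IE}
u(t)=S(t)\phi+\int_0^tS(t-s)f(u(s))ds\quad\textrm{for}\ 0<t<T,
\end{equation}
where the integrals converge absolutely. It is an $L^r$-solution if, in addition, $u\in C([0,T);L^r(\RN))$ and $u(0)=\phi$. It is global if $T=\infty$.
\end{definition}
Such a solution is classical for $t>0$. In the whole paper we set
\begin{equation}\label{d}
d:=\max\Big\{n\in\{1,\ldots,N\}\ \Big|\ n<\frac{2(p+1)}{p-1}\Big\}.
\end{equation}
Thus $d$ is the largest dimension, not exceeding $N$, in which $p$ is Sobolev subcritical. In particular, $d<N$ if and only if $p\ge p_S(N)$.

\begin{theorem}[{\bf Global existence for all data}]\label{A}
Let $N\ge1$, $p>1$ and
\[
1<r<\frac{d(p-1)}{2}.
\]
(i)(Singular data) For every $\phi\in L^r(\RN)$, (\ref{P}) has infinitely many global $L^r$-solutions which are bounded in $L^r(\RN)$.\\
(ii)(Nondecaying data) For every $\phi\in\Lul$, (\ref{P}) has infinitely many global solutions which are bounded in $\Lul$ and converge to $\phi$ in $L^r_{\rm loc}(\RN)$ as $t\to0$.\\
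In both cases these solutions satisfy $\|u(t)\|_\infty\le Ct^{-1/(p-1)}$ for $t>0$, where $C=C(N,p,r)$.
\end{theorem}

\begin{remark}
(i) No smallness, sign or symmetry of $\phi$ is assumed. The case of interest is $d<N$. The proof also applies when $d=N$.\\
(ii) For the Laplacian and the pure power, the data in the nonexistence theorem \cite[Theorem~1.4~(ii)]{GM20} are negative powers of $|x|$. Whenever they are locally integrable, Theorem~\ref{A}~(ii) provides global solutions. These solutions must take negative values at arbitrarily small times.\\
(iii) The theorem covers smooth data whose classical solution blows up. For such data the global solutions are unbounded as $t\to0$.
\end{remark}

If $d<N$, then $d\ge2$ and $d+1\ge2(p+1)/(p-1)$. Hence
\begin{equation}\label{range}
\frac{d(p-1)}2\ge\max\Big\{\frac{p+3}{2},\,p-1\Big\}.
\end{equation}
Using Theorem~\ref{A} for $r<r_c$ and Proposition~\ref{PW}~(i) for $r\ge r_c$, we obtain a condition for solvability that does not involve the dimension.
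\begin{corollary}\label{B}
Let $N\ge1$, $p>1$ and $1<r<\max\{(p+3)/2,p-1\}$. Then (\ref{P}) has a local-in-time $L^r$-solution for every $\phi\in L^r(\RN)$. In particular, this holds in $L^2(\RN)$ for all $N$ and $p$.
\end{corollary}

The exponent $d(p-1)/2$ in Theorem~\ref{A} cannot be replaced by $r_c$ when $p>p_S(N)$. Indeed, $r_c>p+1$ in this case, and the classical energy argument gives the following.
\begin{proposition}\label{C}
If $p+1\le r<\infty$, then there is $\phi\in C_c^\infty(\RN)$ for which (\ref{P}) has no global $L^r$-solution.
\end{proposition}
For $p\ge p_S(N)$, the gap between $d(p-1)/2$ and $p+1$ is at most $\min\{2,(p-1)/2\}$ by (\ref{range}). It tends to $0$ as $p\uparrow p_S(n)$ for each $n=3,\ldots,N-1$. We do not close this gap.

We outline the method. The solution of Proposition~\ref{PK}~(i) in $\R^d$ is unstable. It can be followed up to any given time and then left towards a decaying solution. In this way a point mass of any size and sign is created from the zero initial function. In $\RN$ the same solution concentrates on a plane of codimension $d$, and we call it a \emph{tube}. Its local $L^r$ norm tends to $0$ as $t\to0$ precisely when $r<d(p-1)/2$. At each time $t=4^j$, $j\in\Z$, we use a lattice of tubes to remove the part of the solution that exceeds a small multiple of $t^{-1/(p-1)}$.

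There are three difficulties. First, a tube is unstable under modulations of every wavelength along its plane, so that finitely many parameters cannot control it. However, a modulation of wavelength $\ell$ grows only until a time of order $\ell^2$. We therefore integrate low frequencies backward in time and high frequencies forward, see (\ref{R}). This is a frequency dependent form of the classical Lyapunov--Perron method. Second, a solution which is smooth for $t>0$ must contain all its tubes from the beginning. Their masses depend on the later evolution, which they perturb in turn. We resolve this by the Schauder--Tychonoff theorem. Third, the errors of infinitely many scales have to be summed without any loss of integrability. For this we use the convex function (\ref{Phi}). A transfer from arbitrarily small scales at the initial time also underlies the work of Coiculescu-Palasek~\cite{CP25} on the Navier--Stokes equations, with a different mechanism.

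The paper has six sections. Section~2 contains examples, two lemmas on lattices and the required facts on the $d$-dimensional equation. Tubes are constructed in Section~3. Theorem~\ref{A} is proved in Section~4 and Proposition~\ref{C} in Section~5. In Section~6 we summarize the results and state two conjectures.

\section{Examples and preliminaries}
\subsection{Example}
\begin{example}
(i) If $N\ge3$ and $p\ge5$, then $d=2$, and Theorem~\ref{A} holds for $1<r<p-1$.\\
(ii) If $N\ge4$ and $3\le p<5$, then $d=3$, and it holds for $1<r<3(p-1)/2$. For $p=4$ this is $r<9/2$, while Proposition~\ref{C} applies for $r\ge5$.\\
(iii) The equation $\partial_tu-\Delta u=u^3$ has global $L^2$-solutions for every $\phi\in L^2(\RN)$ in each dimension $N\ge3$.
\end{example}

\subsection{Heat kernel and lattices}
In Sections~2--4 the assumptions of Theorem~\ref{A} are in force. Then $1+2/d<p<p_S(d)$. We set
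\[
\alpha:=\frac1{p-1},\qquad \gamma:=\frac d2-\alpha>0.
\]
We write $x=(y,z)\in\R^d\times\R^{N-d}$; the variable $z$ is absent if $d=N$. Let $G(y,t)$ and $G_N(x,t)$ be the heat kernels of $\R^d$ and $\RN$. We define
\[
\calG h(t):=\int_0^tS(t-s)h(s)ds,\qquad\textrm{so that}\quad \calG[t^{\gamma-1}G]=\gamma^{-1}t^\gamma G.
\]
Equations on a time interval $I\subset(0,\infty)$ are understood in the sense of Duhamel's formula, for functions in $L^\infty_{\rm loc}(I;L^\infty)$.

Two elementary facts will be used in compactness arguments. If sources converge weakly-$*$ and have a common majorant with a finite Duhamel integral, then their Duhamel integrals converge pointwise. The product of a weakly-$*$ convergent sequence and a bounded a.e.\ convergent sequence converges weakly-$*$ to the product of the limits.

\begin{lemma}\label{Llat}
Let $Y\subset\R^d$ be a set whose points have mutual distances at least $\ell$. Let $y\in\R^d$, and let $y_*\in Y$ be a point nearest to $y$. Then
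\[
\sum_{y_0\in Y\setminus\{y_*\}}G(y-y_0,t)\le C(d)\ell^{-d}\quad\textrm{for}\ t>0.
\]
\end{lemma}
\begin{proof}
If $y_0\ne y_*$, then $|y-y_0|\ge\ell/2$. Hence $G(y-y_0,t)\le G((y-y')/2,t)$ for $|y'-y_0|<\ell/2$. We integrate over these disjoint balls and add.
\end{proof}

Let $\langle x\rangle:=(1+|x|^2)^{1/2}$ and $\omega(x):=e^{-\langle x\rangle}$. A function $\mu(z)$ is called \emph{admissible} if either $\mu\equiv0$, or $\mu>0$ and
\[
|\nabla\log\mu|+|\nabla^2\log\mu|\le L.
\]
Here $L=L(N)$ is fixed so large that $e^{-\langle z\rangle}$ is admissible and the next lemma holds. Let $\delta_{y_0}\otimes\mu$ be the measure with density $\mu$ on the plane $\{y=y_0\}$.

\begin{lemma}\label{Lquad}
For $\delta>0$ there are $K\in C_c^\infty(\RN)$, $C_K>0$, $\rho\in(0,1)$ and an exponentially decaying function $\calK\ge0$ with $\|\calK\|_1\le\delta$ that have the following property. For $g\in L^\infty(\RN)$, let
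\[
m^\pm:=C_K\,\omega*|g|\pm\tfrac12K*g,\qquad Y^\pm:=\rho\big(\Z^d\pm(\tfrac14,\ldots,\tfrac14)\big),
\]
and let $\mu_{y_0}(z):=\rho^dm^\pm(y_0,z)$ for $y_0\in Y^\pm$. Then $\mu_{y_0}$ is admissible, $\mu_{y_0}\le\|g\|_\infty$, and
\[
\Big|\sum_{\pm}\sum_{y_0\in Y^\pm}\pm S(4)[\delta_{y_0}\otimes\mu_{y_0}]-S(3)g\Big|\le\calK*|g|.
\]
\end{lemma}
\begin{proof}
The Fourier transform of $G_N(4)$ has no zeros. By Wiener's theorem there is $K\in C_c^\infty$ with $\|G_N(4)*K-G_N(3)\|_1\le\delta/2$. We choose $C_K$ such that $|\nabla^iK|\le C_K\omega$ for $i\le2$. Then
\[
m^\pm\ge\tfrac12C_K\,\omega*|g|,\qquad|\nabla^im^\pm|\le C(N)C_K\,\omega*|g|\quad(i\le2).
\]
This gives the admissibility, and $\mu_{y_0}\le\|g\|_\infty$ if $\rho$ is small.

The sum of $S(4)[\delta_{y_0}\otimes\mu_{y_0}](x)$ over $Y^\pm$ is a Riemann sum in $y'$ for $\int G_N(x-x',4)m^\pm(x')dx'$. Within distance $\sqrt d$ of $x'$, the gradient of the integrand is at most $C\omega(x-x')(\omega*|g|)(x')$. Hence the sum differs from $S(4)m^\pm$ by at most $C\rho\,\omega*\omega*|g|$, where $C$ is independent of $\rho$. Since $m^+-m^-=K*g$, we can take $\calK:=|G_N(4)*K-G_N(3)|+2C\rho\,\omega*\omega$ with small $\rho$.
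\end{proof}

\subsection{The equation in $\R^d$}
In the variables $w(y,t)=t^{-\alpha}v(\xi,s)$, $\xi=y/\sqrt t$, $s=\log t$, the equation $\partial_tw-\Delta_yw=w^p$ becomes
\begin{equation}\label{SV}
\partial_sv=\calL_0v+v^p,\qquad\calL_0:=\Delta+\tfrac12\xi\cdot\nabla+\alpha.
\end{equation}
The operator $\calL_0$, with its maximal domain, is self-adjoint in $\mathcal H:=L^2(\R^d,e^{|\xi|^2/4}d\xi)$ and has a compact resolvent, see \cite{EK87}. Moreover, $\calL_0G(\cdot,1)=-\gamma G(\cdot,1)$. We use the following known result.
\begin{proposition}[\cite{HW82,PTW86}]\label{PHW}
If $1+2/d<p<p_S(d)$, then $\calL_0U+U^p=0$ has a positive radial solution $U\in C^2(\R^d)$ with $U(\xi)\le Ce^{-|\xi|^2/4}$.
\end{proposition}
Integrating the radial equation, we see that $-C\varrho e^{-\varrho^2/4}\le U'(\varrho)<0$ for $\varrho=|\xi|>0$. We set
\[
H(y,t):=t^{-\alpha}U(y/\sqrt t)\le Ct^\gamma G(y,t),\qquad \calL:=\calL_0+pU^{p-1}.
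\]
Let $X\subset\mathcal H$ be the space with the norm $\|v\|_X:=\|v/G(\cdot,1)\|_\infty$.

The Emden--Fowler variables in the next proof are a standard tool. For uniqueness results on $U$, see \cite{DH98,Y96}.
\begin{lemma}\label{Ldich}
The largest eigenvalue $\Lambda$ of $\calL$ is positive and simple. Its spectral projection $P$ is bounded on $X$, and there is $\kappa_0>0$ such that
\[
\|e^{s\calL}(I-P)v\|_X\le Ce^{-\kappa_0s}\|v\|_X\quad\textrm{for}\ s\ge0.
\]
\end{lemma}
\begin{proof}
The principal eigenvalue is simple, and it is positive because $\calL U=(p-1)U^p$. We claim that all the other eigenvalues are at most $-1/2$. We decompose into spherical harmonics, or into even and odd functions if $d=1$. Since $\calL\partial_iU=-\frac12\partial_iU$ and $U'<0$, the largest eigenvalue in degree one is $-1/2$. In higher degrees the quadratic form is smaller.

The radial function $\Psi:=2\alpha U+\varrho U'\in\mathcal H$ satisfies $\calL\Psi=-\Psi$. By Sturm's theorem it suffices to show that $\Psi$ has exactly one zero in $(0,\infty)$. The function $q(\log\varrho):=\varrho^{2\alpha}U(\varrho)$ satisfies $q'=\varrho^{2\alpha}\Psi$ and
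\[
q''+Dq'-Bq+q^p=0,\qquad D:=d-2-4\alpha+\varrho^2/2,\quad B:=2\alpha(d-2-2\alpha).
\]
The energy $\frac12q'^2-\frac B2q^2+\frac1{p+1}q^{p+1}$ tends to $0$ at $\pm\infty$, and its derivative is $-Dq'^2$. Since $D$ is increasing, the energy is nonnegative. At a zero of $q'$ we thus have $q^{p-1}\ge(p+1)B/2$. Hence $q^{p-1}>B$ and $q''<0$ there. Therefore $q'$ has exactly one zero, and the claim follows.

Let $v_0\in X$ and $v(s):=e^{s\calL}v_0$. Suppose that $\|v(s)\|_{\mathcal H}\le Ce^{bs}\|v_0\|_X$ with some $b>-\gamma/2$. We fix a ball $B_R$ outside which $pU^{p-1}\le\gamma/2$. Local parabolic estimates give $\|v(s)\|_{L^\infty(B_R)}\le Ce^{bs}\|v_0\|_X$. Since $e^{s\calL_0}$ has norm $e^{-\gamma s}$ on $X$,
\[
\|v(s)\|_X\le e^{-\gamma s}\|v_0\|_X+\int_0^se^{-\gamma(s-s')}\Big(\frac\gamma2\|v(s')\|_X+Ce^{bs'}\|v_0\|_X\Big)ds'.
\]
Gronwall's inequality yields $\|v(s)\|_X\le Ce^{bs}\|v_0\|_X$. First we take $v_0=G(\cdot,1)$ and $b=\Lambda$. Since $e^{-\Lambda s}v(s)\to Pv_0\ne0$ in $\mathcal H$, the principal eigenfunction belongs to $X$, and $P$ is bounded on $X$. Next we take $v_0$ in the range of $I-P$ and $b=-\kappa_0:=-\min\{1/2,\gamma/4\}$.
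\end{proof}

\begin{lemma}\label{LW}
There are positive solutions $W_m$, $m>0$, of $\partial_tW-\Delta_yW=W^p$ in $\R^d\times(0,\infty)$ such that
\begin{align}
&W_m\le C\min\{t^\gamma,m\}G,\qquad |W_m-W_{m'}|\le Ct^{-\alpha}|\log(m/m')|,\label{W1}\\
&t^\alpha\|W_m(t)-H(t)\|_\infty\to0\quad\textrm{as}\ t^\gamma/m\to0,\label{W2}\\
&\|W_m(1)-mG(1)\|_\infty=o(m)\quad\textrm{as}\ m\to0.\label{W3}
\end{align}
\end{lemma}
\begin{proof}
If $\tilde U$ is a stationary solution of (\ref{SV}) with $0\le\tilde U\le U$, then the symmetry of $\calL_0$ gives $\int U\tilde U(U^{p-1}-\tilde U^{p-1})e^{|\xi|^2/4}d\xi=0$. Hence $\tilde U=0$ or $\tilde U=U$.

For $1/2<\vartheta<1$, $\vartheta U$ is a stationary supersolution. The solution of (\ref{SV}) starting from it therefore decreases to $0$. We translate it in $s$ so that its value at $(\xi,s)=(0,0)$ is $U(0)/2$. As $\vartheta\to1$, its initial time tends to $-\infty$. Along a subsequence we obtain a solution $0<v\le U$ on $\R^d\times\R$ which is nonincreasing in $s$ and satisfies $v(0,0)=U(0)/2$. Thus $v\to U$ as $s\to-\infty$ and $v\to0$ as $s\to\infty$, uniformly in $\xi$. Interior Schauder estimates in the variables $(y,t)$ give $|\nabla v|+|\Delta v|\le Ce^{-|\xi|^2/8}$. Hence $\partial_sv$ is bounded.

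Let $W:=t^{-\alpha}v(y/\sqrt t,\log t)\le H$. For large $t$ we have $W^{p-1}\le\gamma/(2t)$, and so $W\le Ct^{\gamma/2}G$. It follows that $\int_1^\infty\|W\|_\infty^{p-1}dt<\infty$. For $t\ge t_0$,
\[
e^{(t-t_0)\Delta_y}W(t_0)\le W(t)\le\exp\Big(\int_{t_0}^\infty\|W\|_\infty^{p-1}dt'\Big)e^{(t-t_0)\Delta_y}W(t_0).
\]
Hence $W\le C\min\{t^\gamma,1\}G$, the mass of $W(t)$ increases to some $m_\infty\in(0,\infty)$, and $t^{d/2}\|W(t)-m_\infty G(t)\|_\infty\to0$ as $t\to\infty$. After a translation in $s$ we may assume that $m_\infty=1$. Then $W_m:=t^{-\alpha}v(y/\sqrt t,\log t-\gamma^{-1}\log m)$ has the stated properties.
\end{proof}

\section{Solutions concentrating on a plane}
Let $\e>0$ be a small parameter, and let
\[
p_0:=\min\{1,p-1\},\qquad\nu:=\frac{p_0}{5+2\gamma},\qquad\lambda:=1-\frac\nu2,\qquad\eta:=\e^\nu.
\]
Constants $C$ are independent of $\e$, and $o(1)$ refers to $\e\to0$. Both are uniform with respect to the functions $\mu$ and $c$ below. The interaction of a tube with the rest of the solution will be represented by a measurable coefficient $c$ in the scale invariant equation
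\begin{equation}\label{Pc}
\partial_tw-\Delta w=f(w)+\frac{c(x,t)}{t}|w|,\qquad|c|\le\eta.
\end{equation}

\begin{proposition}[Tubes]\label{PT}
Let $\e$ be small. For every admissible $\mu\le\e$ and every $c$, there is a solution $w=w[\mu,c]$ of (\ref{Pc}) in $\RN\times(0,1]$ such that
\begin{align}
&|w|\le CE,\qquad E(x,t):=t^\gamma\min\big\{1,(\mu(z)t^{-\gamma})^\lambda\big\}G(y,t),\label{T1}\\
&\big|w(1)-S(1)[\delta_0\otimes\mu]\big|\le o(1)\,\e\,(\mu(z)/\e)^\lambda e^{-|y|^2/8},\label{T2}\\
&|w(1)|\le C\e\,(\mu(z)/\e)^\lambda e^{-|y|^2/8}.\label{T3}
\end{align}
If $\mu_i\to\mu$ pointwise and $c_i\to c$ weakly-$*$, then $w[\mu_i,c_i]\to w[\mu,c]$ pointwise.
\end{proposition}

\subsection{The linearized equation at $H$}
Let $V_H:=pH^{p-1}$, regarded as a function on $\RN\times(0,1]$.
\begin{lemma}\label{LR}
There is a linear operator $R$ with the following property. If $|h|\le t^{\gamma-1}G$ in $\RN\times(0,1]$, then
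\[
|Rh|\le Ct^\gamma G\quad\textrm{and}\quad Rh=\calG[V_HRh+h].
\]
If such functions $h_i$ converge weakly-$*$ to $h$, then $Rh_i\to Rh$ pointwise.
\end{lemma}
\begin{proof}
Let $\calT(t,s)$ be the evolution operator of $\partial_t-\Delta_y-V_H$ in $\R^d$. In similarity variables it is $e^{\log(t/s)\calL}$. We split it into the parts $\calT^-$ and $\calT^+$ corresponding to $I-P$ and $P$. The rank one operator $\calT^+(t,s)$ is also defined for $t<s$. At time $t$ we use the norm $\sup_y|\cdot|/(t^\gamma G(y,t))$. Lemma~\ref{Ldich} gives
\[
\|\calT^-(t,s)\|\le C(s/t)^{\kappa_0}\quad(s\le t),\qquad\|\calT^+(t,s)\|\le C(t/s)^\Lambda\quad(s,t>0).
\]
Let $\chi\in C_c^\infty(\R^{N-d})$ be real, even and equal to $1$ on the unit ball. Let $\Pi_s$ be the Fourier multiplier in $z$ with the symbol $\chi(\sqrt s\,\xi)$; if $d=N$, let $\Pi_s=I$. As operators on $L^\infty(\R^{N-d})$,
\[
\|e^{(t-s)\Delta_z}(I-\Pi_s)\|\le Ce^{-t/(2s)}\quad(s\le t),\qquad\|e^{(t-s)\Delta_z}\Pi_s\|\le C\quad(t\le s).
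\]
To see this, we may take $s=1$ by scaling. The first bound is clear for $t\le2$. For $t\ge2$, each Schwartz seminorm of $(1-\chi)e^{-(t-1)|\xi|^2}$ is $O(e^{-t/2})$. The symbols $\chi e^{(1-t)|\xi|^2}$, $0\le t\le1$, are bounded in $C_c^\infty$, which gives the second bound. We define
\begin{equation}\label{R}
\begin{split}
Rh(t):={}&\int_0^te^{(t-s)\Delta_z}\big\{\calT^-(t,s)+(I-\Pi_s)\calT^+(t,s)\big\}h(s)ds\\
&-\int_t^1e^{(t-s)\Delta_z}\Pi_s\calT^+(t,s)h(s)ds.
\end{split}
\end{equation}
Then
\[
\frac{|Rh|}{t^\gamma G}\le C\int_0^t\Big\{\Big(\frac st\Big)^{\kappa_0}+\Big(\frac ts\Big)^\Lambda e^{-t/(2s)}\Big\}\frac{ds}s+C\int_t^1\Big(\frac ts\Big)^\Lambda\frac{ds}s\le C.
\]
The same bounds show that the kernel of $R$ is absolutely integrable against $s^{\gamma-1}G$. This implies the last assertion.

The evolution operator of $\partial_t-\Delta-V_H$ in $\RN$ is $e^{(t-s)\Delta_z}\calT(t,s)$. By (\ref{R}), $Rh$ satisfies the corresponding Duhamel formula with the source $h$ between any two positive times. Hence $(\partial_t-\Delta)Rh=V_HRh+h$. Since $S(t-t_0)|Rh(t_0)|\le Ct_0^\gamma G(t)\to0$ as $t_0\to0$, the integral identity follows.
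\end{proof}

\subsection{Tubes with a variable density}
We set $w[0,c]:=0$ and assume from now on that $\mu>0$. We use the norms
\[
\|v\|_E:=\sup\frac{|v|}{E},\qquad\|h\|_{E/t}:=\sup\frac{t|h|}{E}.
\]
Our approximate solution is
\[
\bw(y,z,t):=e^{t\Delta_z}\big[W_{\mu(\cdot)}(y,t)\big](z),\qquad V:=p\bw^{p-1}.
\]
Let $\zeta(z,t):=t\mu(z)^{-1/\gamma}$, so that $E=t^\gamma\min\{1,\zeta^{-\lambda\gamma}\}G$. Since $\mu(z')\le e^{L|z-z'|}\mu(z)$, (\ref{W1}) gives
\begin{equation}\label{bw}
\bw\le CE,\qquad V\le Ct^{-1}\min\{1,\zeta^{-\gamma(p-1)}\}.
\end{equation}
Let $\e_1:=\e^{1/(1+2\gamma)}$. Since $\min\{\sqrt t,\e t^{-\gamma}\}\le\e_1$, (\ref{W1}) also gives
\[
|W_{\mu(z')}-W_{\mu(z)}|\le Ct^{-\alpha}\min\{|z-z'|,\e t^{-\gamma}\}\le C\e_1t^{-\alpha}\big(1+|z-z'|/\sqrt t\big).
\]
Averaging in $z'$, we obtain $|\bw-W_{\mu(z)}|\le C\e_1t^{-\alpha}$. Therefore,
\begin{equation}\label{diff}
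\big|W_{\mu(z')}^{p-1}-\bw(y,z,t)^{p-1}\big|\le C\e_1^{p_0}t^{-1}\big(1+|z-z'|/\sqrt t\big).
\end{equation}
The error $\mathcal E:=\bw^p-(\partial_t-\Delta)\bw$ is the integral of $W_{\mu(z')}(\bw(y,z,t)^{p-1}-W_{\mu(z')}^{p-1})$ against the heat kernel in $z-z'$. Since $W_{\mu(z')}\le Ce^{L|z-z'|}E$ and $\e_1^{p_0}\le\eta$, we have
\begin{equation}\label{err}
\|\mathcal E\|_{E/t}\le C\eta.
\end{equation}

\begin{lemma}\label{LP}
For small $\e$ there are linear operators $\mathcal P$ and $\mathcal Q$ such that
\[
(\partial_t-\Delta-V)\mathcal Ph=h+\mathcal Qh,\qquad\|\mathcal Ph\|_E\le C\|h\|_{E/t},\qquad\|\mathcal Qh\|_{E/t}\le\tfrac14\|h\|_{E/t}.
\]
\end{lemma}
\begin{proof}
Let $\zeta_0\in(0,1)$ be fixed below, and let $\Omega:=\{\zeta<\zeta_0\}$. Note that $E=t^\gamma G$ in $\Omega$. We may assume that $\|h\|_{E/t}=1$. We define $v=\mathcal Ph$ by
\begin{equation}\label{defP}
v=\calG\big[\one_{\Omega^c}Vv+\one_\Omega V_HRh+h\big].
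\end{equation}

First, we solve (\ref{defP}). By (\ref{bw}), $t\one_{\Omega^c}V\le\Upsilon(\zeta):=C(\zeta_0)\,\zeta(1+\zeta)^{-1-\gamma(p-1)}$. Let
\[
\Theta:=e^{Bt}t^\gamma G(y,t)\,(1+\zeta)^{-\lambda\gamma}\exp\Big(\int_0^\zeta\Upsilon(\zeta')\frac{d\zeta'}{\zeta'}\Big).
\]
The logarithms of the last two factors have bounded first and second derivatives with respect to $\log\zeta$. Since $\mu$ is admissible, we can fix $B=B(\zeta_0)$ such that $|\Delta_z\Theta|\le B\Theta$. Then $\Theta$ is comparable to $E$, and
\[
(\partial_t-\Delta)\Theta\ge t^{-1}\big((1-\lambda)\gamma+\Upsilon(\zeta)\big)\Theta.
\]
We have $\Theta\ge\calG[(\partial_t-\Delta)\Theta]$, and $\Upsilon$ is bounded. Hence $\calG[E/t]\le C\Theta$, and $\calG[\one_{\Omega^c}V\Theta]\le\vartheta\Theta$ with some $\vartheta=\vartheta(\zeta_0)<1$. Since $|\one_\Omega V_HRh+h|\le CE/t$, (\ref{defP}) has a unique solution with $\|v\|_E<\infty$, and $\|v\|_E\le C(\zeta_0)$.

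Second, we estimate the remainder. By (\ref{defP}),
\[
\mathcal Qh=\one_\Omega(V_H-V)Rh+\one_\Omega V(Rh-v).
\]
The constant in Lemma~\ref{LR} is independent of $\zeta_0$. By (\ref{W2}) and (\ref{diff}) we can therefore fix $\zeta_0$ such that the first term is at most $E/(8t)$ in modulus for all small $\e$. For the second term, Lemma~\ref{LR} and (\ref{defP}) give
\[
|Rh-v|=\big|\calG[\one_{\Omega^c}(V_HRh-Vv)]\big|\le CG(y,t)\int_0^ts^{\gamma-1}\big(e^{(t-s)\Delta_z}\one_{\Omega^c}(s)\big)(z)ds.
\]
If $\zeta(z,t)<\zeta_0\le\zeta(z',s)$, then $\mu(z')/\mu(z)\le(s/t)^\gamma$, and hence $L|z-z'|\ge\gamma\log(t/s)$. By Chebyshev's inequality, in $\Omega$ we have
\[
|Rh-v|\le Ct^\gamma G\int_0^1\tau^{\gamma-1}\min\Big\{1,\frac{C\sqrt t}{|\log\tau|}\Big\}d\tau.
\]
Since $t\le\e^{1/\gamma}$ in $\Omega$, the right-hand side is $o(1)E$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{PT}]
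The function $w=\bw+\mathcal Ph$ solves (\ref{Pc}) if
\begin{equation}\label{fix}
h=-\mathcal Qh+\mathcal E+\big\{f(\bw+\mathcal Ph)-f(\bw)-V\mathcal Ph\big\}+\frac ct|\bw+\mathcal Ph|.
\end{equation}
By (\ref{bw}) and (\ref{err}), the right-hand side has norm at most $C_*\eta$ when $h=0$. On the ball $\|h\|_{E/t}\le2C_*\eta$ we have $|\mathcal Ph|\le C\eta t^{-\alpha}$, and so $|f'(\bw+\mathcal Ph)-V|\le C\eta^{p_0}/t$. Thus the right-hand side has Lipschitz constant at most $1/4+C\eta^{p_0}\le1/2$ on this ball. Hence (\ref{fix}) has a unique solution in the ball, and $|w-\bw|\le C\eta E$. This proves (\ref{T1}).

At $t=1$ we have $\eta E=\e^{1+\nu/2}(\mu/\e)^\lambda G$. The geometric mean of the bounds (\ref{W1}) and (\ref{W3}) gives $|W_m(1)-mG(1)|\le o(1)me^{-|y|^2/8}$ for $m\le\e$. Since $e^{\Delta_z}\mu\le C\mu\le C\e(\mu/\e)^\lambda$, we obtain (\ref{T2}) and (\ref{T3}).

It remains to prove the continuity. If the limit $\mu$ vanishes, it follows from (\ref{T1}). Otherwise $E_i$, $\bw_i$, $V_i$ and $\mathcal E_i$ converge pointwise, and $\one_{\Omega_i}$ converges a.e. The fixed points $h_i$ and the sources in (\ref{defP}) are bounded by $Ct^{\gamma-1}G$. From any subsequence we can extract one along which both converge weakly-$*$. Then $Rh_i$ and $\mathcal P_ih_i$ converge pointwise, and we can pass to the limit in (\ref{defP}), in (\ref{fix}) and in the bounds on $h_i$ and $\mathcal P_ih_i$. The uniqueness for these two equations identifies the limit as $w[\mu,c]$.
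\end{proof}

\section{Existence in the supercritical case}
For $j\in\Z$, let
\[
t_j:=4^j,\qquad M_j:=\e t_j^{-\alpha}.
\]
Since $r<d(p-1)/2$, we have $\gamma>\alpha(r-1)$. We fix $\kappa\in(0,1/2)$ such that
\begin{equation}\label{sigma}
\sigma:=\gamma(1-\kappa)-\alpha(r-1)>0.
\end{equation}
The remaining parameters are chosen in the following order. First we fix $\delta\in(0,4^{-\alpha-1}]$ satisfying (\ref{delta}) below; it depends only on $N$, $p$ and $r$. Lemma~\ref{Lquad} then gives $K$ and $\rho$. Finally, $\e$ is taken small. Constants $C$ may depend on $K$ and $\rho$, but not on $\e$, $\phi$ or the integer $n$ below. The terms $o(1)$ are uniform in $\phi$, $n$ and $j$.

\subsection{Approximate solutions}
In this subsection no integrability of $\phi$ is needed. We fix $n\ge1$ and let
\[
\mathcal C:=\big\{c\in L^\infty(\RN\times(0,t_n))\ \big|\ |c|\le\eta,\ c=0\ \textrm{for}\ t<t_{-n}\big\}.
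\]
For $c\in\mathcal C$ we define tubes and a background $b$ by induction on the level $j=-n,\ldots,n-1$. Let $b_{-n}$ be $\phi$ truncated at the heights $\pm M_{-n+1}/2$. Suppose that $b_j$ is given and
\begin{equation}\label{ind}
\|b_j\|_\infty\le M_j.
\end{equation}
We define $g_j$ so that $b_j+g_j$ is $b_j$ truncated at $\pm M_{j+1}/2$. In particular, $g_{-n}=0$. We apply Lemma~\ref{Lquad} to $g(x)=t_j^\alpha g_j(2^jx)$ and obtain densities $\mu_{y_0}\le\e$. The \emph{tubes of level $j$} are the functions
\[
\pm t_j^{-\alpha}w[\mu_{y_0},c_{y_0}](2^{-j}y-y_0,2^{-j}z,t/t_j),\qquad y_0\in Y^\pm,
\]
where $c_{y_0}(y,z,t):=\pm c(2^j(y+y_0),2^jz,t_jt)$. They solve (\ref{Pc}) on $(0,t_j]$ with the same coefficient $c$. We call $2^jy_0$ the center of the tube. Let $w_j$ be the sum of these tubes, and let $w_j^*$ be the sum of their absolute values. By (\ref{T3}),
\begin{equation}\label{rel}
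\|w_j^*(t_j)\|_\infty\le CM_j.
\end{equation}

At the time $t_j$ these tubes are added to the background. That is, $b$ is the solution of (\ref{Pc}) on $[t_j,t_{j+1})$ with $b(t_j)=b_j+w_j(t_j)$. Since $\e^{p-1}=o(\eta)$, the comparison principle shows that $b$ exists on this interval and
\begin{equation}\label{b}
|b(t)|\le2S(t-t_j)|b(t_j)|\le CM_j,\qquad t|b|^{p-1}\le\eta.
\end{equation}
Let $b_{j+1}$ be the limit of $b(t)$ as $t\uparrow t_{j+1}$. With $h:=f(b)+c|b|/t$ we have
\begin{equation}\label{step}
b_{j+1}=S(3t_j)(b_j+g_j)+e_j'+e_j'',
\end{equation}
where
\[
e_j':=S(3t_j)\big(w_j(t_j)-g_j\big),\qquad e_j'':=\int_{t_j}^{t_{j+1}}S(t_{j+1}-t)h(t)dt.
\]
By Lemma~\ref{Lquad} and (\ref{T2}), $\|e_j'\|_\infty\le(\delta+o(1))M_j$. By (\ref{b}), $\|e_j''\|_\infty\le C\eta M_j$. Since $\delta M_j\le M_{j+1}/4$, we obtain (\ref{ind}) for $j+1$. This completes the induction.

On $[t_j,t_{j+1})$ we set
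\[
u:=b+\sum_{j<i<n}w_i,\qquad w^*:=\sum_{j<i<n}w_i^*,\qquad u^*:=|b|+w^*.
\]
The function $u$ has no jumps at the times $t_j$.

\begin{lemma}\label{Lfix}
There is $c\in\mathcal C$ such that $\partial_tu-\Delta u=f(u)$ on $[t_{-n},t_n)$. Moreover,
\begin{equation}\label{ubound}
u^*\le Ct^{-\alpha},\qquad|c|\le(p+1)t(u^*)^{p-1}.
\end{equation}
\end{lemma}
\begin{proof}
Let $c\in\mathcal C$ and $t\in[t_j,t_{j+1})$. By (\ref{T1}), a tube of level $i>j$ with center $y_1$ is bounded by
\[
Ct^\gamma\min\big\{1,(\e(t_i/t)^\gamma)^\lambda\big\}G(y-y_1,t).
\]
Let $k$ be the least integer with $(t_k/t)^\gamma\ge\e^{-1/2}$. By Lemma~\ref{Llat} and (\ref{b}),
\begin{equation}\label{old}
|b|+\sum_{j<i<k}w_i^*\le C\e t^{-\alpha}+Ct^{-\alpha}\sum_{i<k}\big(\e(t_i/t)^\gamma\big)^\lambda\le C\e^{1/4}t^{-\alpha}.
\end{equation}
The coordinates of the centers of level $i$ are odd multiples of $\rho2^{i-2}$. Hence the centers of all the levels $i\ge k$ are distinct nonzero points of $\rho2^{k-2}\Z^d$. By Lemma~\ref{Llat}, these tubes, except for one with the nearest center, contribute at most
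\begin{equation}\label{young}
Ct^\gamma t_k^{-d/2}=Ct^{-\alpha}(t/t_k)^{d/2}\le C\e^{1/2}t^{-\alpha}.
\end{equation}
Thus $u^*\le Ct^{-\alpha}$, and at each point one summand $w_0$ of $u$ satisfies $u^*-|w_0|\le C\e^{1/4}t^{-\alpha}$.

For $t\ge t_{-n}$ we define
\[
\tilde c:=\frac{t}{u^*}\Big(f(u)-f(b)-\sum f(w)\Big),
\]
where the sum runs over the tubes $w$ of levels $i>j$. We set $\tilde c:=0$ where $u^*=0$ or $t<t_{-n}$. We have $|f(u)-f(w_0)|\le p(u^*)^{p-1}(u^*-|w_0|)$, and the remaining terms in the parentheses are bounded together by $(u^*)^{p-1}(u^*-|w_0|)$. Hence
\begin{equation}\label{ctilde}
|\tilde c|\le(p+1)t(u^*)^{p-2}(u^*-|w_0|)\le\min\big\{C\e^{p_0/4},\,(p+1)t(u^*)^{p-1}\big\}.
\end{equation}
Since $\nu<p_0/4$, $\tilde c\in\mathcal C$ for small $\e$.

The set $\mathcal C$ is convex, and it is compact and metrizable in the weak-$*$ topology. We check by induction on $j$ that $b_j$, the tubes of level $j$ and $b$ converge pointwise when $c$ converges weakly-$*$. If $b_j$ converges, then so do the densities. The tubes then converge by Proposition~\ref{PT}, and their sums converge by dominated convergence. The sources $h$ are bounded, so every subsequence of the backgrounds has a further subsequence that converges pointwise on $[t_j,t_{j+1}]$. Its limit solves the limiting problem (\ref{Pc}), whose bounded solution is unique. This proves the induction step.

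Consequently $\tilde c$ converges pointwise; where the limit of $u^*$ vanishes we use (\ref{ctilde}). By the Schauder--Tychonoff theorem there is $c\in\mathcal C$ with $\tilde c=c$. For this $c$,
\[
\partial_tu-\Delta u=f(b)+\sum f(w)+\frac ctu^*=f(u).\qedhere
\]
\end{proof}

\subsection{Estimates in $L^r(\RN)$}
Let $\phi\in L^r(\RN)$, and let $c$ be given by Lemma~\ref{Lfix}. With $\beta:=(p-1)/2$ we define
\[
a_j:=M_j^{-\beta}\int_{\RN}|b_j|^{r+\beta}dx,\qquad A_j:=\sum_{i=j}^n4^{-\sigma(i-j)}a_i.
\]
\begin{lemma}\label{Lcount}
All $b_j$ belong to $L^r(\RN)$. There is $C_0=C_0(p,r)$ such that, for $t\in[t_j,t_{j+1})$,
\begin{align}
&\|e_j'\|_1\le(C_0\delta+o(1))M_j^{1-r}a_j,\label{e1}\\
&\|w_j^*(t_j)\|_1+\e\|w^*(t)\|_1\le CM_j^{1-r}A_j.\label{w1}
\end{align}
\end{lemma}
\begin{proof}
Suppose that $b_j\in L^r(\RN)$. We first show that the densities of level $j$ satisfy
\begin{equation}\label{count}
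\sum_{y_0\in Y^+\cup Y^-}\int(\mu_{y_0}(z)/\e)^\kappa dz\le C2^{-jN}M_j^{-r}a_j.
\end{equation}
They vanish if $j=-n$. If $j>-n$, then $b_j=S(3t_{j-1})b(t_{j-1})+e_{j-1}''$. The first term has Lipschitz constant at most $C2^{-j}M_j$, and $\|e_{j-1}''\|_\infty\le M_{j+1}/16$. Hence $|b_j|>M_{j+1}/4$ in a ball of radius $2^j/C$ around every point where $g_j\ne0$. By Chebyshev's inequality, the set $\{g_j\ne0\}$ meets at most $C2^{-jN}M_j^{-r}a_j$ dyadic cubes of side $2^j$. Let $2^jx_l$ be their centers. Then
\[
\mu_{y_0}(z)\le C\e\sum_le^{-|(y_0,z)-x_l|},
\]
and (\ref{count}) follows from the subadditivity of the $\kappa$-th power.

Since $\kappa\le\lambda$, (\ref{T3}) and (\ref{count}) give $\|w_j^*(t_j)\|_1\le CM_j^{1-r}a_j$. By (\ref{rel}) and (\ref{b}), $b_{j+1}\in L^r(\RN)$. The first assertion follows by induction. Similarly, Lemma~\ref{Lquad} and (\ref{T2}) give $\|e_j'\|_1\le\delta\|g_j\|_1+o(1)M_j^{1-r}a_j$. This implies (\ref{e1}), because
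\[
\|g_j\|_1\le M_j\big|\{|b_j|>M_{j+1}/2\}\big|\le C_0M_j^{1-r}a_j.
\]
Finally, the minimum in (\ref{T1}) is at most $(\mu/\e)^\kappa t^{-\gamma\kappa}$. For $i>j$ we obtain from (\ref{count}) and (\ref{sigma}) that
\[
\e\|w_i^*(t)\|_1\le C(t/t_i)^{\gamma(1-\kappa)}M_i^{1-r}a_i\le CM_j^{1-r}4^{-\sigma(i-j)}a_i.
\]
Summing over $i$, we get (\ref{w1}).
\end{proof}

\begin{lemma}\label{LLr}
We have $\sum_{j=-n}^na_j\le C\|\phi\|_r^r$ and
\begin{equation}\label{Lr}
\|u(t)\|_r\le\|\phi\|_r+C\e^{-1}A_j^{1/r}\quad\textrm{for}\ t\in[t_j,t_{j+1}).
\end{equation}
\end{lemma}
\begin{proof}
Let $t\in[t_j,t_{j+1})$ and $Z:=|b|+\e w^*$. By (\ref{rel}), (\ref{b}), (\ref{ubound}) and (\ref{w1}),
\begin{equation}\label{Z}
Z\le CM_j,\qquad\int Z^{r+\beta}dx\le CM_j^\beta A_j.
\end{equation}
Both $|c|$ and $t|b|^{p-1}$ are bounded by $\eta$ and by $C(t^\alpha u^*)^{p-1}$. We take the geometric mean and use $t^\alpha u^*\le CZ/M_j$. Then
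\begin{equation}\label{h}
|h|\le C\eta^{1/2}t^{-1}M_j^{-\beta}Z^{1+\beta}.
\end{equation}
Since $a_{j+1}\le4^\sigma A_j$, H\"older's inequality gives
\begin{equation}\label{e2}
\int|b_{j+1}|^{r-1}|e_j''|dx\le\|b_{j+1}\|_{r+\beta}^{r-1}\int_{t_j}^{t_{j+1}}\|h(t)\|_{\frac{r+\beta}{1+\beta}}dt\le C\eta^{1/2}A_j.
\end{equation}

We introduce the function
\begin{equation}\label{Phi}
\Phi_j(s):=|s|^r-\kappa_1M_j^{-\beta}|s|^{r+\beta},\qquad\kappa_1:=\frac{r(r-1)}{(r+\beta)(r+\beta-1)}\in(0,1).
\end{equation}
On $[-M_j,M_j]$ it is even, convex and nonnegative, and $|\Phi_j'(s)|\le r|s|^{r-1}$. Let
\[
J_j:=\int\Phi_j(b_j)dx=\|b_j\|_r^r-\kappa_1a_j\ge0,\qquad\kappa_2:=\kappa_1(1-4^{-\alpha\beta}).
\]
Then $\int\Phi_j(b_{j+1})dx=J_{j+1}+\kappa_2a_{j+1}$. By (\ref{step}) and the convexity,
\[
\Phi_j(b_{j+1})\le\Phi_j\big(S(3t_j)(b_j+g_j)\big)+r|b_{j+1}|^{r-1}(|e_j'|+|e_j''|).
\]
We integrate this, and use Jensen's inequality, $|b_j+g_j|\le|b_j|$, (\ref{e1}) and (\ref{e2}). The result is
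\[
J_{j+1}+\kappa_2a_{j+1}\le J_j+(rC_0\delta+o(1))A_j.
\]
Our condition on $\delta$ is
\begin{equation}\label{delta}
8rC_0\delta\le\kappa_2(1-4^{-\sigma}).
\end{equation}
Hence, for small $\e$,
\begin{equation}\label{Ly}
J_{j+1}+\kappa_2a_{j+1}\le J_j+\frac{\kappa_2}2(1-4^{-\sigma})A_j.
\end{equation}
Note that $(1-4^{-\sigma})\sum_{i<j}A_i\le\sum_{i<j}a_i+A_j$ and that $J_{-n}+\kappa_2a_{-n}\le\|\phi\|_r^r$. Summing (\ref{Ly}), we obtain
\begin{equation}\label{sum}
J_j+\kappa_2a_j+\frac{\kappa_2}2\sum_{i=-n}^{j-1}a_i\le\|\phi\|_r^r+\frac{\kappa_2}2A_j\quad\textrm{for}\ -n\le j\le n.
\end{equation}
Since $A_n=a_n$, the case $j=n$ gives the first assertion. Moreover, $\|b_j\|_r^r\le\|\phi\|_r^r+2A_j$. By (\ref{Z}) and (\ref{h}), $\|h(t)\|_r\le Ct^{-1}A_j^{1/r}$. Now
\[
\|u(t)\|_r\le\|b_j\|_r+\|w_j^*(t_j)\|_r+\int_{t_j}^t\|h(s)\|_rds+\|w^*(t)\|_r.
\]
We estimate the second and fourth terms by (\ref{w1}), (\ref{rel}) and (\ref{ubound}), and obtain (\ref{Lr}).
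\end{proof}

\begin{proof}[Proof of Theorem~\ref{A}~(i)]
We fix a small $\e$, and write $u_n$, $a_j^{(n)}$ and $A_j^{(n)}$ for the objects constructed above, with $a_j^{(n)}:=0$ for $|j|>n$. By (\ref{ubound}) and parabolic estimates, a subsequence of $u_n$ converges locally uniformly in $\RN\times(0,\infty)$ to a function $u$ with $|u|\le Ct^{-\alpha}$. By Lemma~\ref{LLr} we may assume that $a_j^{(n)}\to a_j^\infty$ for each $j$, where $\sum_{j\in\Z}a_j^\infty<\infty$. Then $A_j^{(n)}$ converges to $A_j^\infty:=\sum_{i\ge j}4^{-\sigma(i-j)}a_i^\infty$, and $A_j^\infty\to0$ as $j\to-\infty$. By (\ref{Lr}) and Fatou's lemma,
\begin{equation}\label{limsup}
\sup_{t>0}\|u(t)\|_r<\infty,\qquad\limsup_{t\to0}\|u(t)\|_r\le\|\phi\|_r.
\end{equation}

Next, we pass to the limit in
\[
u_n(t)=S(t-t_{-n})u_n(t_{-n})+\int_{t_{-n}}^tS(t-s)f(u_n(s))ds.
\]
We have $b_{-n}\to\phi$ in $L^r(\RN)$. By (\ref{w1}), $\|u_n(t_{-n})-b_{-n}\|_1\le C\e^{-1}M_{-n}^{1-r}\|\phi\|_r^r\to0$. Let $r_0:=\min\{r,p\}>1$. Then
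\[
\|f(u_n(s))\|_{r/r_0}\le Cs^{-\alpha(p-r_0)}\|u_n(s)\|_r^{r_0},\qquad\alpha(p-r_0)<1.
\]
Hence the integral converges absolutely at $s=0$, uniformly in $n$, and $u$ satisfies (\ref{IE}). Furthermore, $u(t)-S(t)\phi\to0$ in $L^{r/r_0}(\RN)$ as $t\to0$. Thus $u(t)\to\phi$ weakly in $L^r(\RN)$. By (\ref{limsup}) and the uniform convexity of $L^r(\RN)$, the convergence is strong. The continuity for $t>0$ follows from $f(u)\in L^\infty_{\rm loc}((0,\infty);L^r(\RN))$. Therefore $u=u^\e$ is a global $L^r$-solution.

Finally, we show that there are infinitely many solutions. Fix $(x,t)$. The integer $k$ in the proof of Lemma~\ref{Lfix} tends to $\infty$ as $\e\to0$. For small $\e$, the point of $\rho2^{k-2}\Z^d$ nearest to $y$ is the origin, which is not a center. Then (\ref{young}) bounds all the tubes of levels $i\ge k$. Together with (\ref{old}), this shows that $u^\e(x,t)\to0$ as $\e\to0$. If $\phi\ne0$, then no $u^\e$ vanishes identically, and so the family $\{u^\e\}$ is infinite.

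If $\phi=0$, we take the single tube $w=w[\e e^{-\langle z\rangle},0]$. It is nontrivial by (\ref{T2}). By (\ref{T1}) it satisfies (\ref{IE}) and
\[
\|w(t)\|_r^r\le\|w(t)\|_\infty^{r-1}\|w(t)\|_1\le Ct^\sigma.
\]
By (\ref{T3}), $|w(1)|\le C\e G(y,2)$. Since $p>1+2/d$, the function $\|G(t+1)\|_\infty^{p-1}$ is integrable on $(1,\infty)$. For small $\e$, the comparison principle extends $w$ to $t\ge1$ with $|w|\le2C\e G(y,t+1)$ and with a bounded $L^r$ norm. The translates of $w$ are distinct solutions.
\end{proof}

\subsection{Nondecaying data}
\begin{proof}[Proof of Theorem~\ref{A}~(ii)]
We use the same functions $u_n$ and the same locally uniform limit $u$. Let $x_0\in\RN$ and $\psi(x):=e^{-|x-x_0|}$. In this proof all integrals over $\RN$ and all $L^q$ norms, including those defining $a_j$ and $J_j$, are taken with respect to $\psi\,dx$. The constants are independent of $x_0$. We estimate only the levels $j\le j_0$, where $j_0<0$ is fixed after $K$ and $\rho$ and before $\e$.

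Since $\psi(x)\le e^{|x-x'|}\psi(x')$, the convolution with a kernel $k$ has norm at most the unweighted integral of $|k(x)|e^{|x|}$ on each weighted $L^q$ space. Hence $S(t)$ has norm at most $1+C_12^j$ for $t\le3t_j$, where $C_1=C_1(N)$. We choose $j_0$ such that $2^{j_0}\le\kappa/2$, $C_12^{j_0}\le1/4$, and the convolution with $2^{-jN}\calK(2^{-j}\cdot)$ has norm at most $2\delta$ for $j\le j_0$.

The weight $\psi$ is comparable to a constant on each cube of side $2^j$, and $\psi(2^jx)\le e^{\kappa|x-x_l|/2}\psi(2^jx_l)$. Therefore the proof of (\ref{count}) gives the same inequality with the factor $\psi(2^jy_0,2^jz)$ inserted in the integral. Thus (\ref{e1}) holds with $2\delta$ in place of $\delta$, and the tubes of levels $i\le j_0$ are estimated as before.

The centers of the levels $i>j_0$ are distinct points of $\rho2^{j_0-1}\Z^d$, and each of these tubes is bounded by a translate of $Ct^\gamma G$. By (\ref{sigma}), they contribute at most $C\e t^\gamma\le CM_j^{1-r}t_j^\sigma$ to $\e\|w^*(t)\|_1$. Hence (\ref{w1}), (\ref{Z}) and (\ref{e2}) hold for $j<j_0$ with the new definition
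\[
A_j:=\sum_{i=j}^{j_0}4^{-\sigma(i-j)}a_i+t_j^\sigma.
\]
The inequality $(1-4^{-\sigma})\sum_{i<j}A_i\le\sum_{i<j}a_i+A_j$ remains valid.

Jensen's inequality now gives (\ref{Ly}) with $(1+C_12^j)J_j$ in place of $J_j$. Let $J^*:=\max_{j\le j_0}J_j$. Then (\ref{sum}) holds for $j\le j_0$ with the additional term $C_12^jJ^*$ on the right. Taking first $j=j_0$ and then an arbitrary $j$, we obtain
\[
\frac{\kappa_2}2\sum_{i\le j_0}a_i\le\|\phi\|_r^r+1+\frac{J^*}4,\qquad J^*\le2\|\phi\|_r^r+2+\frac{J^*}2.
\]
Thus $J^*$ and $\sum_{i\le j_0}a_i$ are bounded uniformly in $n$ and $x_0$. For $t\in[t_j,t_{j+1})$ and $j<j_0$, (\ref{Lr}) is replaced by
\[
\|u_n(t)\|_r\le(1+C_12^j)\big(\|\phi\|_r^r+C_12^jJ^*\big)^{1/r}+C\e^{-1}A_j^{1/r}.
\]
For $t\ge t_{j_0}$ we use (\ref{ubound}). Hence (\ref{limsup}) holds for the weighted norm, and the supremum there is bounded uniformly in $x_0$. In particular, $u$ is bounded in $\Lul$.

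For fixed $(x,t)$, the kernels $G_N(x-\cdot,t-s)$, $0\le s\le t/2$, are bounded by a multiple of $\psi$. The passage to the limit in the proof of (i) therefore gives (\ref{IE}), and $u(t)\to\phi$ in $L^r(\psi\,dx)$ as $t\to0$. The proof of the multiplicity is unchanged.
\end{proof}

\section{Nonexistence of global solutions for $r\ge p+1$}
Let $I(v):=\frac12\|\nabla v\|_2^2-\frac1{p+1}\|v\|_{p+1}^{p+1}$. We use Levine's theorem \cite{L73}, see also \cite[Theorem~17.6]{QS07}: if $v\in H^1(\RN)\cap L^\infty(\RN)$ and $I(v)<0$, then the bounded solution starting from $v$ blows up in finite time.

\begin{proof}[Proof of Proposition~\ref{C}]
We take $\phi\in C_c^\infty(\RN)$ with $I(\phi)<0$, and suppose that $u$ is a global $L^r$-solution. If $u\in C([0,\infty);L^q)$ with $q\ge p$, then (\ref{IE}) gives $u\in C([0,\infty);L^{q/p})$. By iteration and interpolation, $u\in C([0,\infty);L^q)$ for all $q\in[1,r]$. By parabolic regularity, $u(t)\in H^1\cap L^\infty$ for $t>0$. We multiply the equation by $v:=u-\phi$ and integrate. Since $v(t)\to0$ in $L^2\cap L^{p+1}$,
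\[
\int_0^t\|\nabla v\|_2^2ds\le\int_0^t\|f(u)+\Delta\phi\|_{\frac{p+1}p}\|v\|_{p+1}ds=o(t)\quad\textrm{as}\ t\to0.
\]
Hence $I(u(s_i))\to I(\phi)<0$ along some sequence $s_i\downarrow0$. By Levine's theorem $u$ blows up in finite time, which is a contradiction.
\end{proof}

\section{Summary and conjectures}
For nonnegative solutions of (\ref{P}), the threshold for solvability in $L^r(\RN)$ is $N(p-1)/2$. We have shown that without the sign condition every initial function is solvable, even globally, when $1<r<d(p-1)/2$. This holds also for nondecaying data (Theorem~\ref{A}). The range contains $r=2$ for every $p\ge p_S(N)$, and consequently local solvability in $L^2(\RN)$ holds for all $N$ and $p$ (Corollary~\ref{B}). Global solvability fails for $r\ge p+1$ (Proposition~\ref{C}).

The range $d(p-1)/2\le r<p+1$ for $p\ge p_S(N)$ is not decided here, and we do not treat $r=1$. We also do not treat the fractional Laplacian, because Lemma~\ref{Ldich} relies on ordinary differential equations and (\ref{R}) on the separation of the variables $y$ and $z$. We expect the following.

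\begin{conjecture}
If $p=p_S(n)$ for an integer $3\le n\le N$, then for every $1<r<p+1$ and every $\phi\in L^r(\RN)$, (\ref{P}) has a global $L^r$-solution.
\end{conjecture}
\begin{conjecture}
Let $0<\theta<2$, and let $d\le N$ be a positive integer with $d<\theta(p+1)/(p-1)$. Then Theorem~\ref{A} holds for $\partial_tu+(-\Delta)^{\theta/2}u=|u|^{p-1}u$ in the range $1<r<d(p-1)/\theta$.
\end{conjecture}

\end{document}
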